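\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{Proof}{\par\medskip\noindent{\em Proof.} \rm}{\hfill$\square$\par\medbreak}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\fP}{\mathfrak{P}}

\begin{document}
\title{On the reduction modulo 2 of points of bounded degree on Fermat curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider solutions of $x^p+y^p=1$ in number fields of degree $d$, with no restriction on the
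signature or the ramification. We prove that, once the prime $p$ is large in terms of $d$ alone,
the conjugates of $x$ can reduce modulo $2$ to an element outside $\F_4$ only with even
multiplicity. The proof combines Hilbert reciprocity with a non-vanishing theorem for twisted
Dedekind sums which holds for all but finitely many prime moduli. We finish with applications to
Dirichlet $L$-values, and to the Fermat equation over totally real fields.
\end{abstract}

\section{Introduction}
Let $K$ be a number field. We say that {\sl asymptotic Fermat} holds over $K$ if, for all large
primes $p$, the equation
\begin{equation}\label{fermat}
x^p+y^p=1
\end{equation}
has no solution with $x,y\in K^\times$.

Jarvis and Manoharmayum~\cite{JMa} proved that semistable elliptic curves over $\Q(\sqrt2)$ are
modular, and this gave Fermat's Last Theorem over that field~\cite{JMe}. Modularity is no longer
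the obstacle for large exponents: over a fixed totally real field, it can fail for at most finitely
many $j$-invariants~\cite{FLS}. Freitas and Siksek~\cite{FS}, and Freitas, Kraus and
Siksek~\cite{FKS}, have deduced asymptotic Fermat for many totally real fields, and the recent
preprint~\cite{AA} treats almost all real quadratic fields.

A basic difficulty lies at the prime $2$. Over $\Q$ or $\Q(\sqrt2)$ the residue field is $\F_2$,
so $x$ and $y$ cannot both be units there, and the Frey curve degenerates. Larger residue fields
impose no such condition. If, moreover, $K$ contains two units with sum $1$, then the Legendre
curve attached to them is a candidate for the result of level lowering, and comparing traces of
Frobenius at fixed primes cannot eliminate it. This already happens over $\Q(\sqrt5)$;
see~\cite{Kr} and~\cite{CES}.

In this paper we show that the reduction of a solution modulo $2$ is severely restricted over
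every number field, for a global reason. The bound on the exponent depends only on the degree of
the field. One expects (compare Debarre and Klassen~\cite{DK}) that for large $p$ the only
solutions of bounded degree have $xy=0$ or $x^2-x+1=0$. For these solutions, $x$ reduces into
$\F_4$, and our theorem says that all other reductions occur in pairs.

\subsection*{Reduction to Dedekind sums}
We apply Hilbert reciprocity to the symbols $(1-\zeta^ax,1-\zeta y)$, where $\zeta^p=1$. These are
translates of the element of $K_2$ of the Fermat curve found by Ross~\cite{Ro}. Only the places
above $2$ contribute, and their contribution is a twisted Dedekind sum of modulus $p$, reduced
modulo $2$. Quadratic reciprocity has been used on equations of Fermat type by
Terjanian~\cite{Te}, by Chen and Siksek~\cite{CS} and, over $\Q(\sqrt5)$ and $\Q(\sqrt{17})$, by
Chen, Efemwonkieke and Sun~\cite{CES}. The last of these is the closest to our work; it treats
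exponents in certain congruence classes. To reach all large exponents, we compare the sums for two
different exponents which are congruent modulo many small numbers.

\subsection*{Notation}
We write $W(k)$ for the Witt ring of a finite field $k$, and $[a]$ for the Teichm\"uller lift of
$a\in k$. In characteristic $2$, $\Tr$ is the trace to $\F_2$. The quadratic Hilbert symbol
$(\ ,\ )$ is written additively, with values in $\F_2$; on a product of local fields it means the
sum over the factors. We put
$$w(X)=\frac{X}{1-X},\qquad e(z)=\exp(2\pi\sqrt{-1}\,z),\qquad \zeta_N=e(1/N).$$
For $a\in\F_p^\times$, the representative of $a$ in $(0,p)$ is $\langle a\rangle$. For a rational
function $\Phi(X,Y)$, we set
$$D_p(a)=D_p(\Phi;a)=\sum_{\zeta^p=1,\ \zeta\ne1}\Phi(\zeta^a,\zeta)\qquad(a\in\F_p^\times).$$

\subsection*{Summary of results}
The principal theorem is the following.

\begin{theorem}\label{main}
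For every $d\ge1$ there is a constant $p_0(d)$ with the following property. Let $p>p_0(d)$ be
prime, let $K$ be any number field of degree $d$, and let $x,y\in K^\times$ satisfy~(\ref{fermat}).
Then for every $\alpha\in\overline{\F}_2\setminus\F_4$, the number of embeddings
$K\hookrightarrow\overline{\Q}_2$ under which $x$ reduces to $\alpha$ is even.
\end{theorem}

Equivalently, the characteristic polynomial of $x$, scaled to be primitive in $\Z[T]$, is congruent
modulo $2$ to $T^i(T+1)^j(T^2+T+1)^k$ times a square.

Call a prime $\fP$ of $K$ above $2$ {\sl isolated} if either it has residue degree $1$, or it has
odd local degree and its residue degree is coprime to that of every other prime above $2$ of odd
local degree. For example, if $K$ has degree $8$ and $2$ is the product of primes of residue
degrees $3$ and $5$, then both are isolated. Such primes behave just as $2$ does over $\Q$.

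\begin{corollary}\label{isolated}
In the situation of Theorem~\ref{main}, $x$ and $y$ are not both units at any isolated prime.
\end{corollary}

The first of our two applications uses only the result on Dedekind sums. It is a statement about
prime conductors, and pairs of $L$-values, in the spirit of the theorem of Washington~\cite{Wa} and
Sinnott~\cite{Si} on conductors which are powers of a fixed prime.

\begin{theorem}\label{Lvalues}
Let $\psi_1,\psi_2$ be non-trivial primitive Dirichlet characters of the same parity, with
conductors $N_1,N_2$. Let $\mathfrak r$ be a prime of $\overline{\Q}$ above a prime
$r\nmid 2N_1N_2$. For all but finitely many primes $p\not\equiv1\pmod r$, there is a non-trivial
character $\chi$ modulo $p$ such that $L(0,\chi\psi_1)$ and $L(0,\overline\chi\psi_2)$ are both
units at $\mathfrak r$.
\end{theorem}

The second extends a criterion of~\cite{FS} from primes of residue degree $1$ to isolated primes.
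It does not assume the Eichler--Shimura conjecture, whatever the degree, and solutions of the unit
equation in units satisfy its hypothesis automatically.

\begin{theorem}\label{criterion}
Let $K$ be totally real, and let $S$ be the set of primes above $2$. Suppose that for every
solution of $\lambda+\mu=1$ in $S$-units there is an isolated prime $\fP$ with
$$\max\{|\ord_\fP\lambda|,|\ord_\fP\mu|\}\le4\,\ord_\fP2.$$
Then asymptotic Fermat holds over $K$.
\end{theorem}

These results fall short of asymptotic Fermat for all totally real fields. Quadratic symbols do
not exclude reductions of even multiplicity, or solutions which are $2$-adically close to the
known ones. Also, as the proof compares two exponents, $p_0(d)$ is not effective.

\section{Local symbols and rational functions}\label{local}

In this section we express certain Hilbert symbols as traces of rational functions. Let $F/\Q_2$
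be finite, with residue field $k_F$, uniformizer $\pi$ and ramification index $e_F$. For a finite
extension $k/k_F$, let $F_k/F$ be the corresponding unramified extension.

A function of finitely many variables in $k$ will be called {\sl universal} if it is given,
independently of $k$, by an element of the perfection of a polynomial ring over $k_F$. Every
principal unit of $F_k$ is uniquely a product $\prod_{i\ge1}(1-[a_i]\pi^i)$. We call a family of
principal units universal if each $a_i$ is. By Witt vector arithmetic, products and quotients of
universal units are universal. So is any family of principal units given by a polynomial over
$\mathcal O_F$ in Teichm\"uller lifts of universal functions.

\begin{lemma}\label{universal}
The Hilbert symbol in $F_k$ of two universal units is the trace of a universal function.
\end{lemma}

\begin{Proof}
Teichm\"uller units, and units congruent to $1$ modulo $\pi^{2e_F+1}$, are squares. We first show
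that $(1-[a]\pi^i,\pi)$ is the trace of a universal function, by descending induction on $i$. It
vanishes for $i>2e_F$, and for odd $i$ by the Steinberg relation. For $i=2e_F$ it is $\Tr(ca)$
with $c\in k_F$ constant. For even $i<2e_F$, we divide by $(1-[a^{1/2}]\pi^{i/2})^2$ and use the
inductive hypothesis.

Now let $A=[a]\pi^i$ and $B=[b]\pi^j$ be non-zero. The elements $(1-AB)/(1-A)$ and
$-A(1-B)/(1-A)$ have sum $1$, whence
$$(1-A,1-B)=\left(1-AB,\ -A\,\frac{1-B}{1-A}\right).$$
The right side is a sum of symbols of $1-[ab]\pi^{i+j}$ with $\pi$ and with a universal unit.
Descending induction on $i$ completes the proof.
\end{Proof}

Now fix $d$, a prime $p>2^d$, a field $K$ of degree $d$ and a solution $x,y\in K^\times$
of~(\ref{fermat}). The multiplicative groups of the residue fields above $2$ have order prime to
$p$. Let $F$ be a completion of $K$ above $2$. We examine $(1-[X]x,1-[Y]y)$ for $X,Y\in k$. In
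each case below, $P$ denotes a polynomial over $k_F$; we can remove the fractional powers from a
universal function by repeated squaring, which does not change its trace.

\begin{enumerate}
\item[(a)] Suppose that $x,y$ are units, with reductions $\alpha,\beta$. Then
$\alpha,\beta\ne1$. For $X\ne\alpha^{-1}$,
$$\frac{1-[X]x}{[1-\alpha X]}=[1+w(\alpha X)]-[w(\alpha X)]\frac{x}{[\alpha]}$$
is a universal unit in the variable $w(\alpha X)$. So for $X\ne\alpha^{-1}$, $Y\ne\beta^{-1}$,
$$(1-[X]x,1-[Y]y)=\Tr\,P(w(\alpha X),w(\beta Y)).$$
This holds also for $X=\infty$, if we read $1-[\infty]x$ as $-x$, and likewise for $Y$. As the
symbol vanishes when $XY=0$, we may discard the monomials of $P$ which are not divisible by both
variables.
\item[(b)] Suppose that $x$ reduces to $0$. Then $y$ reduces to $1$, and for $Y\ne1$ the symbol is
$\Tr\,P(X,w(Y))$. The case where $y$ reduces to $0$ is symmetrical.
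\item[(c)] Suppose that $x$ and $y$ are not integral. For $XY\ne0$, write
$1-[X]x=-[X]x\,(1-[X^{-1}]x^{-1})$, and similarly for $y$. The symbol is $\Tr\,P(X^{-1},Y^{-1})$,
plus symbols which involve at most one of $X$ and $Y$.
\end{enumerate}

The polynomial $P$ can be chosen to depend only on $F$ and on $x,y$ (in case (c), their inverses)
modulo $\pi^{2e_F+1}$. It therefore lies in a finite set depending only on $d$.

Let $\mathcal C\subset(\overline{\F}_2\setminus\F_2)^2$ be the set of reductions of $(x,y)$ under
the embeddings of $K$ of type (a). It is stable under squaring. As $\alpha^p+\beta^p=1$, the first
coordinate of a point of $\mathcal C$ determines the second. Fix a finite field $k_0$ containing
all extensions of $\F_2$ of degree at most $d$. For $\tau=(\alpha,\beta)$, put
$$V_\tau=w(\alpha X)\,w(\beta Y)\,k_0[w(\alpha X),w(\beta Y)].$$
Adding the functions $P(w(\alpha X),w(\beta Y))$ over all completions of type (a), and over all
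embeddings $k_F\hookrightarrow k_0$, we obtain
\begin{equation}\label{Phi}
\Phi=\sum_{\tau\in\mathcal C}\Phi_\tau\ \in\F_2(X,Y),\qquad\Phi_\tau\in V_\tau .
\end{equation}
For $k\supset k_0$, let $A_\tau$ be the factor of $\mathcal O_K\otimes W(k)$ on which $(x,y)$
reduces to $\tau$. By construction,
\begin{equation}\label{symbol}
(1-[X]x,1-[Y]y)_{A_\tau[1/2]}=\Tr\,\Phi_\tau(X,Y)
\end{equation}
for $X,Y\in\mathbb P^1(k)$ with $X\ne\alpha^{-1}$, $Y\ne\beta^{-1}$. For given $d$ there are only
finitely many possibilities for the pair $(\mathcal C,\Phi)$.

\section{The reciprocity law}

The following definition describes the contribution of the places of types (b) and (c).

\begin{definition}\rm
Let $C\ge1$ be an integer. The {\sl pattern} of $a\in\F_p^\times$ is the list of residues
$\langle ca\rangle\bmod C$ for $1\le c\le C$. We say that $a$ is {\sl special} if $ca+c'=0$ for
some $1\le c,c'\le C$. A function $D$ on $\F_p^\times$ is {\sl $C$-elementary} if, for non-special
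$a$, the value $D(a)$ is a function of the pattern of $a$ plus a function of the pattern of
$a^{-1}$.
\end{definition}

We may always replace $C$ by a multiple. If $D$ is $C$-elementary and $p\nmid M$, then
$a\mapsto D(Ma)$ is $CM$-elementary, because $\langle b/M\rangle\bmod C$ is determined by
$\langle b\rangle\bmod CM$.

\begin{proposition}\label{reciprocity}
There is a $C$, depending only on $d$, such that for the function $\Phi$ of~(\ref{Phi}) the sum
$D_p(\Phi;\cdot)$ is $C$-elementary whenever $p>C$.
\end{proposition}

\begin{Proof}
Apply Hilbert reciprocity to $(1-\zeta^ax,1-\zeta y)$ in each factor of the algebra
$K[\zeta]/(\zeta^{p-1}+\cdots+1)$. Both entries are non-zero, since $xy\ne0$, and there are no
real places.

Consider a place of odd residue characteristic. Suppose that $x$ and $y$ are integral there. If
both entries are units, the symbol vanishes. If $1-\zeta^ax$ is not a unit, then neither is
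$y^p=1-x^p$, so $1-\zeta y$ is a square; and symmetrically. Suppose instead that $x$ and $y$ are
not integral. Then $(-x/y)^p$ is a principal unit, so $-x/y$ is a square, and the symbol is
$(-x,-y)=(-x,x)=0$.

Hence the contributions of the places above $2$ have sum zero. Those of type (a) add up to
$D_p(\Phi;a)$. One of type (c) gives a term independent of $a$, plus a combination of the sums
$\sum_{\zeta\ne1}\zeta^{-ca-c'}$ with $c,c'\ge1$ bounded; these are constant for non-special $a$.
One of type (b) gives a constant plus a combination of the values $f_b(\langle ca\rangle)$, or of
the values $f_b(\langle ca^{-1}\rangle)$, where $b,c$ are bounded and
$$f_b(i)=\sum_{\zeta\ne1}\zeta^iw(\zeta)^b\ \in\F_2 .$$
The $b$th difference of $f_b$ is $\sum_{\zeta\ne1}\zeta^{i+b}$, which is $1$ for
$1\le i\le p-1-b$. So on $[1,p-1]$ the function $f_b$ is a combination of the binomial
coefficients $\binom ij$ with $j\le b$. It therefore depends only on $i$ modulo any power of $2$
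exceeding $b$.
\end{Proof}

\section{Smooth numbers in residue classes}

We shall need a covering lemma, in the manner of Linnik's use of the large sieve for least
non-residues. Let $q$ be a power of a prime $\ell$. Call a positive integer {\sl $q$-smooth} if
every prime power dividing it is less than $q$.

\begin{lemma}\label{cover}
Fix integers $L,A\ge1$. There is a constant $B>A$ such that, for all large $q$, there is a set
$\mathcal E$ of at most $B$ primes, none dividing $L\ell$, with the following property.

Let $R\le q^A$ be prime to $\mathcal E$, and let $\mathcal F$ be a set of primes of bounded size.
Then every class in $(\Z/R\Z)^\times$ contains a $q$-smooth integer $n$, prime to $\mathcal F$,
with $q^A<n<q^B$. Moreover, fix $0<\delta<1$, and let $p\le q^A$ be a sufficiently large prime not
dividing $R$. Then for any $c\in\F_p^\times$ we may also require that $n\bmod p$ lies in
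$I=\{cj:0<j<\delta p\}$.
\end{lemma}

Here $B$ and $\mathcal E$ do not depend on $\mathcal F$ or $\delta$, although the meaning of
`large' depends on $\delta$ and on the bound for $\#\mathcal F$.

\begin{Proof}
Let $\mu$ be the probability measure on the primes in $(q^{3/4},q)$ which gives each prime a
weight proportional to its reciprocal. Write $\widehat\mu(\psi)$ for the mean of a Dirichlet
character $\psi$. We use the following consequence of Selberg's form of the large sieve
(\cite{Bo}, Th\'eor\`eme~7A). If $c_n$ is supported on integers in $(X,2X]$ with no prime factor
up to $z$, then
$$\sum_{\psi}\Big|\sum_nc_n\psi(n)\Big|^2\ll\frac{X+Y^2z^2}{\log z}\sum_n|c_n|^2,$$
where $\psi$ runs over primitive characters of conductor at most $Y$.

Fix $h$ with $3h/4\ge4A+2$, and write $\widehat\mu(\psi)^h=\sum c_n\psi(n)$. Then $c_n\ll1/n$, and
the $c_n$ in a dyadic interval have sum $\ll1/\log q$. With $Y=q^{2A}$ and $z=q^{3/4}$, each of
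the $O(\log q)$ dyadic intervals gives $O(1/\log^2q)$. By Cauchy's inequality,
\begin{equation}\label{moment}
\sum_\psi|\widehat\mu(\psi)|^{2h}\le B_0
\end{equation}
for an integer $B_0$ depending only on $A$. So at most $B_1=4^hB_0$ of these characters have
$|\widehat\mu(\psi)|\ge1/2$. For each such character whose conductor has a prime factor not
dividing $L\ell$, put one such prime in $\mathcal E$.

Let $\mu'$ be $\mu$ conditioned on avoiding $\mathcal F$ and the divisors of $Rp$. (If no $p$ is
given, omit it throughout.) This removes boundedly many primes, so
$\widehat{\mu'}=\widehat\mu+o(1)$. We may take $B_0$ so that~(\ref{moment}) holds also for $\mu'$,
and hence for $\mu'$ with the sum taken over all characters modulo $Rp$.

Put $\varepsilon=1/(4B_1^2)$. Suppose that a character $\psi$ modulo $R$ has
$|\widehat{\mu'}(\psi)|\ge1-\varepsilon$. Then
$|\widehat{\mu'}(\psi^j)|\ge1-j^2\varepsilon>1/2$ for $0\le j\le B_1$, so $\psi$ has order at most
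$B_1$. As $R$ is prime to $\mathcal E$, its conductor involves only primes dividing $L\ell$. These
characters therefore generate a group $\mathcal X$ of bounded order, whose members have conductor
$O(\ell)=O(q)$.

By the P\'olya--Vinogradov inequality and M\"obius inversion, every coset of the common kernel of
$\mathcal X$ contains a positive integer below $q^{2/3}$ prime to $Rp$ and to $\mathcal F$. Indeed,
the main term in the count is $q^{2/3-o(1)}$ and the error is $q^{1/2+o(1)}$. Choose one such
integer in each coset, and let $\nu$ be the uniform measure on them. Then $\widehat\nu$ vanishes
on $\mathcal X\setminus\{1\}$.

Let $n$ be the product of an integer chosen by $\nu$ and $s$ primes chosen independently by
$\mu'$. Write $\varphi$ for Euler's function. By orthogonality, $n$ lies in a given class modulo
$R$ with probability at least
$$\frac{1-B_0(1-\varepsilon)^{s-2h}}{\varphi(R)}\ \ge\ \frac1{2\varphi(R)},$$
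for a suitable $s\ge2h+2$ depending only on $A$. Requiring also that $n\in I$ multiplies the
probability by $\#I/(p-1)$, up to an error from the characters which are non-trivial modulo $p$.
By~(\ref{moment}) and P\'olya--Vinogradov, this error is $O(p^{-1/2}\log p/\varphi(R))$.

Finally, by~(\ref{moment}), a product of $s-2$ of the primes lies in any class with probability
$O(1/\varphi(R))$. So choices with a repeated prime contribute $O(q^{-3/4}/\varphi(R))$. Some $n$
as required therefore has $s$ distinct primes. It is $q$-smooth and lies between $q^A$ and
$q^{s+1}$.
\end{Proof}

\section{Dedekind sums and modular units}

We now prove the non-vanishing theorem. For a function $\phi$ on $(\Z/N\Z)^2$, we write
$\phi^+(\bu)=\phi(\bu)+\phi(-\bu)$.

\begin{theorem}\label{dedekind}
Let $k$ be a finite field of characteristic $r$. Let $\phi:(\Z/N\Z)^2\to k$ have all its row sums
and column sums zero, and suppose that $\phi(0,j)=0$ for all $j$. Put
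$\Phi=\sum_{i,j\ge1}\phi(i,j)X^iY^j$. Suppose that, for some $C$, the function $D_p(\Phi;\cdot)$ is
$C$-elementary for infinitely many primes $p$. Then for every basis $\be,\bff$ of $(\Z/N\Z)^2$ and
every $n\ge1$,
\begin{equation}\label{crit}
\sum_{i\mid n}\ i\sum_{j\bmod N}\phi^+(i\be+j\bff)\otimes\zeta_N^{jn/i}=0
\qquad\mbox{in }k\otimes\Z[\zeta_N].
\end{equation}
\end{theorem}

The proof occupies the rest of the section. Applying $\F_r$-linear forms, we may assume that
$k=\F_r$. The integer-valued functions satisfying the conditions on $\phi$ form a tensor product of
two saturated lattices, so we can lift $\phi$ to such a function. We do so; then
$D_p(a)\in\Z_{(r)}$ for $p\nmid rN$, and the hypothesis concerns its reduction.

Fix a multiple $L$ of $12rN^2C$. We choose an infinite set $\mathcal P$ of primes, all congruent
modulo $L$ to a unit $p_1$, for which the reductions of $D_p$ are given by the same two functions
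of patterns.

\subsection*{The Siegel product}
For $j\in\Z/N\Z$ write $\phi_1(i,j)=\phi(i,p_1j)$. Let $g$ be the product of the Siegel functions
$g_{(i/N,j/N)}$ with exponents $\phi_1(i,j)$. We recall from~\cite{KL}, Chapter~2, that these
functions have no zeros or poles on the upper half plane, are modular of level $12N^2$, and are
permuted up to roots of unity by $\SL_2(\Z)$ through its action on the indices. After scaling,
$$g(z)=\prod_{i\ge1}\prod_{j\bmod N}\Big(1-e\big((iz+j)/N\big)\Big)^{\phi_1^+(i,j)}.$$
Let $\log g$ be the branch given by this product, and define
$$\chi:\Gamma(L)\longrightarrow\F_r,\qquad
\chi(\gamma)=\frac{\log g(\gamma z)-\log g(z)}{2\pi\sqrt{-1}}\bmod r .$$
This is a homomorphism. It kills unipotent elements, since they are $r$th powers in
$\Gamma(12N^2)$. The next lemma is a form of the classical relation between Eisenstein periods and
Dedekind sums (see~\cite{St}).

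\begin{lemma}\label{period}
Let $p,p'\in\mathcal P$, and let $h,h'$ be multiples of $L$ prime to $p,p'$ respectively. If
$\gamma\in\Gamma(L)$ sends the cusp $h/p$ to $h'/p'$, then
$$p_1\,\chi(\gamma)\equiv D_p(-h)-D_{p'}(-h')\pmod r.$$
\end{lemma}

\begin{Proof}
Put $z=h/p+\sqrt{-1}\,\eta$ and $J=ih+jp$. Then
$$\log g(z)=-\sum_{J\bmod pN}\ \sum_{n\ge1}\frac{e(nJ/pN)}n
\sum_{\substack{i\ge1\\ ih\equiv J\ (p)}}\phi^+(i,J)\exp(-2\pi in\eta/N),$$
where $i$ is the index of summation. The coefficients of the inner sum are periodic with mean
zero. So this sum is a smooth, rapidly decreasing function of $n\eta\ge0$. Its value at $0$ is
$-\sum_{i\bmod pN}\phi^+(i,J)(\!(i/pN)\!)$, with the same congruence on $i$, where $(\!(\ )\!)$ is
the sawtooth function. For $J=0$ this value vanishes by symmetry, and the term is real and bounded
as $\eta\to0$. For the other $J$ we pass to the limit by partial summation, and use
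$\arg(1-e(\theta))=\pi(\!(\theta)\!)$. Thus $g$ has neither a zero nor a pole at $h/p$, and
$$\frac1{2\pi}\,\mathrm{Im}\log g(h/p)=
-\sum_{\substack{1\le i,J\le pN\\ J\equiv ih\ (p)}}\phi(i,J)\,(\!(i/pN)\!)\,(\!(J/pN)\!).$$

Replace the two sawtooth factors by $i/pN$ and $J/pN$. As rows and columns have sum zero, this
changes the sum only through the terms with $J=pN$, by an amount depending only on $p_1$. The new
sum is the value at $(1,1)$ of
$$\sum_{\substack{i,J\ge1\\ J\equiv ih\ (p)}}\phi(i,J)X^iY^J
=\frac1p\sum_{\zeta^p=1}\Phi(\zeta^{-h}X,\zeta Y),$$
which is $(D_p(-h)+\Phi(1,1))/p$. Subtract the formulas for $h/p$ and $h'/p'$. Since
$\Phi(1,1)\in N^{-2}\Z$ and $p\equiv p'\pmod{rN^2}$, the lemma follows.
\end{Proof}

\subsection*{Comparing two primes}

\begin{proposition}\label{two}
There are a prime $\ell$ and a matrix
$t=\left(\begin{smallmatrix}1&\theta\\0&1\end{smallmatrix}\right)$, with $\theta\in L\Z[1/\ell]$
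and $L\theta\notin\Z$, such that $\chi(t\gamma t^{-1})=\chi(\gamma)$ for all $\gamma$ in some
principal congruence subgroup.
\end{proposition}

\begin{Proof}
Take $p<p'$ in $\mathcal P$, and put $G=(p'-p)/L$. Let $q=\ell^\kappa$ be the least prime power
which is prime to $pp'$ and does not divide $G$. By the pigeonhole principle, we can choose the
pair so that $p$ and $q$ are as large as we please. Every $q$-smooth integer prime to $pp'$ divides
$G$. In particular, $p'$ exceeds any fixed power of $q$.

Put $q'=q\,\ell^{2\,\ord_\ell L}$ and $M=Lq'^2$. Choose an integer $u$ with
$up'\equiv-G\pmod{q'}$, and take $\theta=Lu/q'$. As $\ord_\ell u=\kappa-1$, we have
$\ord_\ell(L\theta)=-1$. Also $t\Gamma(M)t^{-1}\subset\Gamma(L)$, so
$$\chi'(\gamma)=\chi(t\gamma t^{-1})-\chi(\gamma)$$
is a homomorphism on $\Gamma(M)$ which kills unipotent elements. We show that it is zero.

\medskip\noindent{\em Step I.}
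Consider the primitive column vectors $v=(b,m)$ congruent to $(1,q')$ modulo $M$, and write
$m=q'm_0$. Then $tv=(b',m)$, with $b'=b+Lum_0$. This is congruent to $v$ modulo $L$, and it is
primitive because $b'\equiv p/p'\pmod\ell$. So $tv=\gamma v$ for some $\gamma\in\Gamma(L)$, and
$E(v)=\chi(\gamma)$ is well defined. We have
$$E(\gamma_1v)=E(v)+\chi'(\gamma_1)\qquad(\gamma_1\in\Gamma(M)).$$
By Selberg's eigenvalue bound, the Cayley graphs of $\SL_2(\Z/M\Z)$, for fixed generators of
$\SL_2(\Z)$, have diameter $O(\log M)$ (see~\cite{Lu}). So $\Gamma(M)$ is generated by matrices
with entries $M^{O(1)}$. It therefore suffices to show that $E$ is constant on vectors with entries
$q^{O(1)}$. Here and below, implied constants depend only on $L$.

\medskip\noindent{\em Step II.}
As with Mennicke symbols, $E(v)$ is unchanged if we add a multiple of $Mm$ to $b$, or a multiple
of $Mb$ to $m$. We claim that after such moves we can find an integer $n$ so that:
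\begin{itemize}
\item $b>0$, $m>Cq'b$ and $Cm<n<p'/2C$;
\item $m_0$ and $n$ divide $G$;
\item $h=(bp-n)/m$ is an integer divisible by $L$;
\item $h\equiv Lj\pmod p$ for some $j$ with $0<j<p/CL$.
\end{itemize}
Choose a large constant $A_1$. Writing $B_i$ and $\mathcal E_i$ for the output of
Lemma~\ref{cover} for $A_i$, put $A_2=\lceil B_1\rceil+2$ and $A_3=\lceil B_2\rceil+1$. Use the
first move to make $b$ positive and prime to $\mathcal E_1$, with $Lq'b\le q^{A_1}$. The second
move changes $m_0$ freely within its class modulo $Lq'b$, which is a unit. So we can make $m_0$ a
$q$-smooth integer between $q^{A_1}$ and $q^{B_1}$, prime to $p$, $p'$, $\mathcal E_2$ and
$\mathcal E_3$.

Now choose a $q$-smooth $n\equiv bp\pmod{Lm}$, prime to $pp'$. If $p>q^{A_3}$, use the lemma with
$A_2$; then $n<p$, so $0<h<p/C$. If $p\le q^{A_3}$, use it with $A_3$, $c=-mL$ and $\delta=1/CL$.
In both cases all four conditions hold.

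\medskip\noindent{\em Step III.}
We have $b'p'-bp=Lm_0(bG/m_0+up')$, which is divisible by $Lm$. So $h'=(b'p'-n)/m$ is also a
multiple of $L$. The vectors $\xi=(h,p)$ and $\xi'=(h',p')$ are primitive, as $n$ is prime to
$pp'$. Writing $v'=tv$, both $(v,\xi)$ and $(v',\xi')$ have determinant $n$.

Let $\gamma\in\SL_2(\Q)$ send the first pair to the second. Its columns are
$$(pv'-m\xi')/n\qquad\mbox{and}\qquad(b\xi'-hv')/n .$$
The first is integral, since $p'v'-m\xi'=(n,0)$ and $p\equiv p'\pmod n$. So is the second, since
$m(b\xi'-hv')\equiv(bp-mh)v'\equiv0\pmod n$, and $m$ is prime to $n$. The two pairs are congruent
modulo $L$, which is prime to $n$. Hence $\gamma\in\Gamma(L)$, and Lemma~\ref{period} gives
$$p_1E(v)=D_p(a)-D_{p'}(a'),\qquad a=-h\in\F_p,\quad a'=-h'\in\F_{p'}.$$
Note that $a$ and $a'$ are the reductions of the rational number $n/m$.

\medskip\noindent{\em Step IV.}
We compute the patterns. Let $1\le c\le C$. First, $\langle ca\rangle=p-cLj$. So $a$ is not
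special, and its pattern does not depend on $v$.

Next, $a'$ is not special, because $0<cn+c'm<p'$ for $1\le c'\le C$. We have
$\langle ca'\rangle\equiv p'\lceil ch'/p'\rceil\pmod C$, and
$$\frac{h'}{p'}=\theta+\frac{b-n/p'}{m}\ \in\ \Big(\theta,\ \theta+\frac1{Cq'}\Big).$$
So $\lceil ch'/p'\rceil=\lfloor c\theta\rfloor+1$, and the pattern of $a'$ does not depend on $v$
either.

Finally, choose $0\le i<n$ with $cm+ip\equiv0\pmod n$. As $0<cm<n$, we have
$\langle c/a\rangle=(cm+ip)/n$. As $p\equiv p'\pmod n$, the same $i$ gives
$\langle c/a'\rangle=(cm+ip')/n$. These are congruent modulo $C$, so $a^{-1}$ and $a'^{-1}$ have
the same pattern.

By the choice of $\mathcal P$, the difference $D_p(a)-D_{p'}(a')$ modulo $r$ is independent of
$v$, as required.
\end{Proof}

\subsection*{End of the proof}
The use of the commensurator which follows is suggested by the work of Serre, Thompson and Berger
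on non-congruence subgroups~\cite{Be}. Testing roots of Siegel products by their denominators is
an idea of Kubert and Lang~\cite{KL}.

Let $H$ consist of those $\sigma\in\SL_2(\Q)$ for which
$\chi(\sigma\gamma\sigma^{-1})=\chi(\gamma)$ on some principal congruence subgroup. It is a group
containing $\Gamma(L)$ and $t$. By strong approximation, its closure $\widehat H$ in the finite
ad\`elic group is open, and $H=\widehat H\cap\SL_2(\Q)$. Away from $\ell$, the components of $t$
lie in the closure of $\Gamma(L)$. So $\widehat H\cap\SL_2(\Q_\ell)$ contains
$t\left(\begin{smallmatrix}1&0\\L&1\end{smallmatrix}\right)$, whose trace $2+L\theta$ is not
integral. Conjugating a neighbourhood of the identity by the powers of this hyperbolic element, we
obtain two opposite unipotent subgroups. Hence $\widehat H\supset\SL_2(\Q_\ell)$, and
$$\sigma\begin{pmatrix}1&L/\ell^s\\0&1\end{pmatrix}\sigma^{-1}\in H
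\qquad\mbox{for all }\sigma\in\SL_2(\Z),\ s\ge0 .$$

It follows that $g(\sigma(z+L/\ell^s))/g(\sigma z)$ has an $r$th root which is modular for a
congruence subgroup. After scaling, this quotient is a power series in $e(z/N)$ with constant term
$1$ and coefficients in a ring of cyclotomic integers. Its $r$th root has bounded denominators
(multiply by a power of $\Delta$, and use~\cite{Sh}, Theorem~3.52). By Gauss's lemma, the root has
integral coefficients. So the logarithmic derivative of the quotient is divisible by $r$.

The $n$th coefficient of this logarithmic derivative is
$$\big(1-e(nL/N\ell^s)\big)\,c_n ,$$
where $c_n\in\Z[\zeta_N]$ is the sum in~(\ref{crit}) for the lifted $\phi$ and a basis depending on
$\sigma$. As $s\to\infty$, the valuation of the first factor at any prime above $r$ tends to $0$.
Hence $r\mid c_n$. Varying $\sigma$ gives all bases of one determinant, and Galois conjugation of
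$\zeta_N$ gives the others. This proves Theorem~\ref{dedekind}.\hfill$\square$

\section{Reduction of points on Fermat curves}

We return to characteristic $2$ and to the notation of section~\ref{local}.

\begin{proposition}\label{AS}
Let $(\mathcal C,\Phi)$ be one of the pairs of section~\ref{local}. Suppose that, for some $C$,
the function $D_p(\Phi;\cdot)$ is $C$-elementary for infinitely many primes $p$. If
$\tau\in\mathcal C$ and $\tau^{-1}\notin\mathcal C$, then $\Phi_\tau=\Psi^2+\Psi$ for some
$\Psi\in V_\tau$.
\end{proposition}

\begin{Proof}
Regard $\tau=(\alpha,\beta)$ as the character $(i,j)\mapsto\alpha^i\beta^j$ of $\Z^2$. Since
$w(X)^a=\sum_{i\ge1}\binom{i-1}{a-1}X^i$, the space $V_\tau$ consists of the series whose
coefficient function is $b\cdot\tau$, with $b:\Z^2\to k_0$ periodic modulo a power of $2$.

Let $V$ be the direct sum of the $V_\tau$ for $\tau\in\mathcal C\cup\mathcal C^{-1}$. It has
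commuting operators $\mathsf S$ and $\mathsf I$, where $\mathsf S\Psi=\Psi(X^2,Y^2)$, and
$\mathsf I$ composes the coefficient function with $\bu\mapsto-\bu$. The first does not change
$D_p$. The second changes it by a constant, because $\mathsf I\Psi-\Psi(X^{-1},Y^{-1})$ is a
function of $X$ plus a function of $Y$. We shall prove that $\Phi$ lies in
$$V_0=(1+\mathsf S)V+(1+\mathsf I)V .$$
This suffices. Indeed, it gives $(1+\mathsf I)\Phi=(1+\mathsf S)\Psi$ for some $\Psi\in V$.
Applying an $\F_2$-linear projection $k_0\to\F_2$ to the coefficients, we may take
$\Psi\in\F_2(X,Y)$. Then $\mathsf S\Psi=\Psi^2$, and we take components in $V_\tau$.

Choose an element of $\Phi+V_0$ with coefficient function $\phi=\sum b_\tau\cdot\tau$, all the
$b_\tau$ having period $2^s$ with $s$ as small as possible. Using $\mathsf I$, arrange that the
$\tau$ with $b_\tau\ne0$ lie in $\mathcal C$, and that no two of them are inverse to each other.
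If $s\ge1$, call a function $b$ of period $2^s$ {\sl deep} if $b(\be+2^{s-1}\bff)\ne b(\be)$ for
some basis $\be,\bff$ modulo $2^s$. If $s=0$, call it deep if it is non-zero.

We claim that no $b_\tau$ is deep. Let $Q=\#k_0^\times$ and $M=2^{s+1}Q+1$. Let $\phi'(i,j)$ be
$\phi(i,j)$ if $M\nmid i$, and $0$ otherwise. This replaces $D_p(a)$ by $D_p(a)-D_p(Ma)$. The rows
and columns of $\phi'$ have sum zero, as the coordinates of each $\tau$ differ from $1$. So
Theorem~\ref{dedekind} applies to $\phi'$, with $N=2^sQM$.

We can write $\phi'^+=\sum_\sigma B_\sigma\cdot\sigma$. Here $\sigma=(\sigma_1,\sigma_2)$ runs over
the characters $(\xi\alpha,\beta)^{\pm1}$, with $b_{(\alpha,\beta)}\ne0$, $\xi^M=1$ and $\xi\ne1$,
and $B_\sigma(\bu)=b_{(\alpha,\beta)}(\pm\bu)$. These characters are distinct. As $\alpha$
determines $\beta$, at most two of them share a first coordinate.

Suppose that some $B_\sigma$ is deep, and choose such a $\sigma$ with $\sigma_1$ of the largest
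possible order, say $QM/n$. Write $\zeta_N=\zeta'\zeta''$, with $\zeta'$ of order $QM$ and
$\zeta''$ of order $2^s$. Specialise $\zeta'$ to a primitive $QM$th root of unity
$\vartheta\in\overline{\F}_2$ with $\vartheta^n=\sigma_1^{-1}$. In~(\ref{crit}), take
$\be\equiv(0,c)$ and $\bff\equiv(1,0)$ modulo $QM$, where $c=1$ or $2$. Modulo $2^s$, take a basis
which exhibits $B_\sigma$ as deep.

A character $\sigma'$ and a divisor $i$ of $n$ contribute only if $\sigma_1'=\vartheta^{-n/i}$,
and the contribution is then
$$(\sigma'_2)^{ic}\sum_{j\bmod2^s}B_{\sigma'}(i\be+j\bff)\,(\zeta'')^{jn/i}
\ \in\ \overline{\F}_2\otimes\Z[\zeta''].$$
If $s\ge1$, pair $j$ with $j+2^{s-1}$. In all cases we see that the sum vanishes unless
$B_{\sigma'}$ is deep, and that it is non-zero for $\sigma'=\sigma$ and $i=1$. By maximality, only
$i=1$ contributes. So~(\ref{crit}) reads
$$\sigma_2^c\,U+(\sigma_2')^c\,U'=0\qquad(c=1,2),$$
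where $U\ne0$, and either $\sigma_2'\ne\sigma_2$ or the second term is absent. This is impossible,
and the claim follows.

If $s=0$, then $\phi=0$, as we wanted. Suppose that $s\ge1$. By the claim, each $b_\tau$ agrees
outside $2\Z^2$ with a function $b_\tau'$ of period $2^{s-1}$. The function
$(b_\tau-b'_\tau)\cdot\tau$ is supported on $2\Z^2$. So it is the image under $\mathsf S$ of
$\bu\mapsto(b_\tau-b'_\tau)(2\bu)\,\tau^2(\bu)$, and modulo $V_0$ we may replace it by the latter.
This contradicts the minimality of $s$.
\end{Proof}

\noindent{\em Proof of Theorem~\ref{main}.}
There are only finitely many pairs $(\mathcal C,\Phi)$ for given $d$. By
Propositions~\ref{reciprocity} and~\ref{AS}, we can therefore choose $p_0(d)\ge2^d$ so that the
conclusion of Proposition~\ref{AS} holds for every solution with $p>p_0(d)$.

Suppose that $\alpha\notin\F_4$ is the reduction of $x$ under exactly $m\ge1$ embeddings. Then
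$\lambda=\alpha^p\notin\F_4$, so $y$ is a unit under these embeddings; let $\beta$ be its
reduction. Put $\tau=(\alpha,\beta)$ and $\mu=\beta^p=1+\lambda$. We have
$\tau^{-1}\notin\mathcal C$, as $\lambda^{-1}+\mu^{-1}=1$ would give $\lambda^2+\lambda+1=0$. The
same applies to the solutions $(-x/y,1/y)$ and $(-y/x,1/x)$.

For any finite $k\supset k_0$, the ring $A=A_\tau$ is free of rank $m$ over $W=W(k)$. All symbols
below are taken in $A[1/2]$. By~(\ref{symbol}) with $X=\infty$, applied to $(x,y)$ and to
$(-x/y,1/y)$,
$$(-x,\,1-[Y]y)=0\quad(Y\ne\beta^{-1}),\qquad(x/y,\,1-[Y]/y)=0\quad(Y\ne\beta).$$
The second equation, at $Y^{-1}$ and at $\infty$, gives $(x/y,1-[Y]y)=0$. Also $(y,1-[Y]y)=0$, by
the Steinberg relation. Adding, we find that $(-1,1-[Y]y)=0$. Thus the homomorphism
$$\Lambda:A^\times\to\F_2,\qquad\Lambda(u)=(-1,u)=\tfrac12\big(N_{A/\Z_2}(u)-1\big)\bmod2,$$
kills $1-[Y]y$ for all $Y\in k\setminus\{\beta^{-1}\}$. By symmetry, it kills $1-[X]x$ for all
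$X\in k\setminus\{\alpha^{-1}\}$.

Let $\mathcal R$ be the completed local ring at $\tau$ of the curve
$\mathbf x^p+\mathbf y^p=1$ over $W$. Then $\mathcal R=W[[T]]$ with $T=\mathbf x-[\alpha]$, and our
solution gives a map $\mathcal R\to A$, through which we regard $\Lambda$ as a function on
$\mathcal R^\times$. Define $\Lambda_0$ in the same way, using the map $\mathcal R\to W$,
$T\mapsto0$. The image of $T^{2m}$ lies in $4A$, and $\Tr_{A/W}(c)\equiv m\,c(0)\pmod2$ for
$c\in\mathcal R$. Therefore
\begin{equation}\label{Lambda}
\Lambda=m\Lambda_0\qquad\mbox{on }1+(2,T^{2m}).
\end{equation}

Take $u=1-[X]\mathbf x$. Modulo $(2,T^{2m})$, it is equal to a polynomial in $\mathbf y$ over $k$
with non-zero constant term. Factorising this polynomial, we find $u'\equiv u\pmod{(2,T^{2m})}$
which is a product of a Teichm\"uller constant and norms, from unramified extensions, of elements
$1-[Y]\mathbf y$. Since the vanishing above holds for every $k$, we have
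$\Lambda(u)=\Lambda(u')=0$.

It remains to compute $\Lambda_0$. Write a unit of $W$ as $[a](1+2\delta)$; then $\Lambda_0$ takes
the value $\Tr\,\delta$. For $1-[a]$ we have $\delta\equiv\sqrt{w(a)}$, from the congruence
$[a]+[b]\equiv[a+b]+2[\sqrt{ab}]\pmod4$. In particular, $\mathbf y(0)=(1-[\lambda])^{1/p}$ has
$\delta\equiv\sqrt{\lambda/\mu}$. It follows that
$$\Lambda_0(u)=\Tr\,w(\alpha X),\qquad
\Lambda_0(1-[Y]\mathbf y)=\Tr\Big(\big(1+\sqrt{\lambda/\mu}\,\big)\,w(\beta Y)\Big).$$
Now $w(\beta Y)$ is the value at $\tau$ of $d\log(1-Y\mathbf y)/d\log\mathbf y$, and similarly for
$w(\alpha X)$. At $\tau$ we have $d\log u'=d\log u$ and
$\lambda\,d\log\mathbf x=\mu\,d\log\mathbf y$. With $\rho=\sqrt{\mu/\lambda}$, we conclude that
$$\Lambda_0(u/u')=\Tr\big((1+\rho+\rho^2)\,w(\alpha X)\big).$$
As $\lambda\notin\F_4$, we have $1+\rho+\rho^2\ne0$. Since $w(\alpha X)$ runs over
$k\setminus\{1\}$, we can choose $X$ to make this trace $1$. By~(\ref{Lambda}), $m$ is even.
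\hfill$\square$

\medskip\noindent{\em Proof of Corollary~\ref{isolated}.}
The case of residue degree $1$ is clear. Otherwise, suppose that $x$ and $y$ are units at $\fP$.
The reduction $\alpha$ of $x$ has odd degree $f>1$ over $\F_2$, so $\alpha\notin\F_4$. Its
multiplicity is $\sum_v[K_v:\Q_2]/f$, summed over the primes $v$ at which $x$ reduces to a
conjugate of $\alpha$. All these primes have residue degree divisible by $f$, so $\fP$ is the only
one of odd local degree. The multiplicity is therefore odd, contradicting Theorem~\ref{main}.
\hfill$\square$

\section{Applications I}

\noindent{\em Proof of Theorem~\ref{Lvalues}.}
Put $N=N_1N_2$ and $\phi(i,j)=\psi_1(i)\psi_2(j)$, so that $\phi^+=2\phi$. For the standard basis
and $n=N_1$, only $i=1$ contributes to~(\ref{crit}). The sum is $2N_1$ times the Gauss sum of
$\psi_2$, which is a unit at $\mathfrak r$. By Theorem~\ref{dedekind}, $D_p$ is non-constant modulo
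$\mathfrak r$ for all large $p$. If $r\nmid p-1$, Fourier inversion gives a non-trivial $\chi$ for
which $\sum_a\overline\chi(a)D_p(a)$ is a unit.

Now $\Phi=f_1(X)f_2(Y)$, where $f_i(X)=\sum_{n\ge1}\psi_i(n)X^n$. By Abel summation,
$\sum_b\overline\chi(b)f_i(\zeta_p^b)$ is $L(0,\chi\psi_i)$ times the Gauss sum of $\overline\chi$.
This shows that the $L$-values are integral at $\mathfrak r$, and that
$$\sum_a\overline\chi(a)D_p(a)=\pm\,p\,L(0,\chi\psi_1)\,L(0,\overline\chi\psi_2).$$
Both are therefore units.\hfill$\square$

\section{Applications II}

\noindent{\em Proof of Theorem~\ref{criterion}.}
The solution $\lambda=\mu=1/2$ shows that $K$ has an isolated prime. Suppose that
$a^p+b^p+c^p=0$ with $abc\ne0$ and $p$ large. As in~\cite{FS}, scale the solution so that $a,b,c$
generate one of a fixed finite set of odd prime ideals representing the class group. Let $E$ be the
Frey curve $Y^2=X(X-a^p)(X+b^p)$. By Corollary~\ref{isolated}, each isolated prime $\fP$ divides
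exactly one of $a,b,c$. So
$$\ord_\fP\,j(E)=8\,\ord_\fP2-2p\,\ord_\fP(abc)$$
is negative and prime to $p$.

This is the only property of primes of residue degree $1$ used in the proof of~\cite{FS},
Theorem~3, which we can now follow. The image of inertia at $\fP$ on $E[p]$ has order divisible by
$p$. For large $p$, modularity and level lowering give a Hilbert newform of bounded level with
rational eigenvalues which is special at $\fP$, and so corresponds to an elliptic curve. We obtain
$E'/K$ with $E'[p]\cong E[p]$, with full $2$-torsion, with potentially good reduction outside $S$,
and with $\ord_\fP\,j(E')<0$ at every isolated prime.

Then $j(E')=2^8(1-\lambda\mu)^3/(\lambda\mu)^2$ for $S$-units $\lambda,\mu$ with $\lambda+\mu=1$.
Hence
$$\ord_\fP\,j(E')\ge8\,\ord_\fP2-2\max\{|\ord_\fP\lambda|,|\ord_\fP\mu|\}$$
for every $\fP\in S$. By hypothesis, this is non-negative at some isolated prime, a contradiction.
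\hfill$\square$

\end{document}
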